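\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newcommand{\ee}{\mathsf e}
\newcommand{\jj}{\mathsf j}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}

\title{Instability of decelerating universes driven by shock formation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the flat Friedmann solutions of the Einstein--Euler equations on $\mathbb T^3$, with equation of state $p=K\mu$ and no cosmological constant, are nonlinearly unstable to the future for every $0<K<1$. This includes the radiation universe. In plane symmetry we treat data of any size: an expanding solution stays smooth forever if and only if it is spatially homogeneous, and every other solution forms a shock. For Gowdy symmetric perturbations of size $\eps$ that contain sound waves, with or without gravitational waves, the shock appears when the scale factor is asymptotic to $C\eps^{-1/(3K)}$, and we identify $C$. As in the work of An, Chen and Yin on elastic waves, we decompose the solution into waves and follow the inverse foliation density. On a torus the waves never separate. We replace separation by two exact cancellations, which give a linear system for this density along each sound characteristic.
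\end{abstract}

\section{Introduction}

We study the future behavior of expanding solutions of the Einstein--Euler equations
\begin{equation}\label{EE}
\mathrm{Ric}-\tfrac12\mathrm{Scal}\,g=(\mu+p)\,U\otimes U+p\,g,\qquad p=K\mu,\qquad 0<K<1,
\end{equation}
with spatial topology $\mathbb T^3$. Here $\mu>0$ is the energy density and $U$ is the unit fluid velocity. The basic solutions are the flat Friedmann--Lema\^itre--Robertson--Walker (FLRW) spacetimes. Their scale factor is the power $2/(3+3K)<1$ of proper time, so their expansion decelerates. The case $K=1/3$ is the standard model of the radiation era.

With a positive cosmological constant and $0<K\le 1/3$, the FLRW solutions are future stable. See Rodnianski--Speck \cite{RS}, Speck \cite{Sp12}, L\"ubbe--Valiente Kroon \cite{LV} and Oliynyk \cite{Ol}. Without it, one expects the opposite. Speck \cite{Sp13} proved that a radiation fluid on a \emph{fixed}, slowly expanding background forms shocks from arbitrarily small perturbations. Pen--Turok \cite{PT} argued that such shocks occur in the early universe. Fajman--Maliborski--Ofner--Oliynyk--Wyatt \cite{FMOOW} used analysis and numerics to locate the transition to instability on fixed power-law backgrounds. For the coupled system \eqref{EE}, the simulations of Marshall \cite{Mar} in Gowdy symmetry show shocks developing from small perturbations. The closest theorem known to us is due to Rendall--St\aa hl \cite{RSt}. They proved finite time breakdown for a class of plane symmetric data with large derivatives. To our knowledge, the instability of FLRW for \eqref{EE} has remained unproved.

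We settle this problem. Our conclusion is that \emph{every inhomogeneous expanding plane symmetric solution forms a shock, however close to or far from FLRW it starts.}

The method comes from the paper of An--Chen--Yin \cite{ACY} on low regularity ill-posedness for elastic waves, which builds on John \cite{John} and Christodoulou--Perez \cite{CP}. One reduces to one space variable and decomposes the gradient into waves $w$. One then replaces each $w$ by the pair $(\rho,\rho w)$, where $\rho$ is the inverse foliation density, and looks for interaction coefficients that vanish. We apply this scheme to a long time problem with periodic data.

\subsection{Statements of equations and main theorems}

We use the constants
\begin{equation}\label{const}
\begin{gathered}
c=\sqrt K=\tanh\omega,\qquad b=1-K,\qquad \gamma=\frac{1+3K}2=2-\frac{3b}2,\\
\kappa=\frac{1+K}{2c}=\coth2\omega,\qquad w_0=\frac\gamma b.
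\end{gathered}
\end{equation}
A \emph{Gowdy symmetric} solution has the form
\begin{equation}\label{metric}
\begin{gathered}
g=-N^2dt^2+B^2dx^2+t^2\big[e^{P}(d\theta^1+Q\,d\theta^2)^2+e^{-P}(d\theta^2)^2\big],\\
U=\cosh u\;N^{-1}\p_t+\sinh u\;B^{-1}\p_x,
\end{gathered}
\end{equation}
where all unknowns depend only on $t\ge1$ and $x\in\mathbb R/\mathbb Z$. The map $\Phi=(P,Q)$ describes gravitational waves. The solution is \emph{plane symmetric} if $\Phi$ is constant. Set
\begin{equation}\label{vars}
\tau=\log t,\quad m=N^2t^2\mu,\quad \ell=\frac B{Nt},\quad X=\ell^{-1}\p_x,\quad
s=\frac1{2\kappa}\log\frac m3,\quad R_\pm=s\pm u.
\end{equation}
The FLRW solution is $R_\pm=0$, $\Phi=0$, $\ell=\ell_0t^{-\gamma}$, with a constant $\ell_0>0$. Its scale factor is $t$.

The data at $t=1$ are smooth functions $(\ell,m,u,\Phi,\p_\tau\Phi)$ with $\ell,m>0$. We call them \emph{admissible} if their total momentum vanishes, see \eqref{adm}. This is the only constraint. Let $[1,t_*)$ be the maximal interval of smooth existence, and put $\tau_*=\log t_*$. We say that \emph{a shock forms} if $t_*<\infty$ and the following hold.
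\begin{enumerate}[(a)]
\item $N^{\pm1}$, $B^{\pm1}$, $\mu^{\pm1}$, $u$ and $\Phi$ are bounded on $[1,t_*)$.
\item Along some sound characteristic, as $t\to t_*$, the inverse foliation density is comparable to $t_*-t$, and $U(\mu)\gtrsim(t_*-t)^{-1}$.
\end{enumerate}

\begin{thm}\label{T1}
Let $0<K<1$, and take admissible plane symmetric data of any size. If $u\equiv0$ and $m$ is constant initially, the solution is spatially homogeneous and $t_*=\infty$. In every other case a shock forms.
\end{thm}

The second theorem allows gravitational waves and gives the time of the shock. It involves the linearization of the fluid equations at FLRW,
\begin{equation}\label{lin}
\big(\p_\tau\pm c\,\ell_0^{-1}e^{\gamma\tau}\p_x\big)\dot R_\pm=(\gamma-1)\dot R_\pm-\dot R_\mp.
\end{equation}

\begin{thm}\label{T2}
Let $0<K<1$. Take admissible Gowdy data that depend smoothly on $\eps$ and equal the FLRW data at $\eps=0$. Assume that $\dot R=\p_\eps(R_+,R_-)|_{\eps=0}$ is initially not constant in $x$. Then the limits
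\[
\Psi_\pm(z)=\pm\ell_0^{-1}\lim_{\tau\to\infty}e^{(1-\gamma)\tau}(\p_x\dot R_\pm)\Big(\tau,\ z\pm\frac{c(e^{\gamma\tau}-1)}{\gamma\ell_0}\Big)
\]
exist uniformly in $z$, and $\Psi_*:=\max_{\pm,z}(-\Psi_\pm(z))>0$. For small $\eps>0$ a shock forms, and
\begin{equation}\label{life}
\lim_{\eps\to0^+}\eps\,t_*^{3K}=\frac{6K}{(1-K)\Psi_*}.
\end{equation}
Moreover $\sup_{t<t_*}\|R_\pm(t)\|_{L^\infty}\to0$ as $\eps\to0^+$.
\end{thm}

\begin{cor}\label{C1}
Let $0<K<1$ and $k\in\mathbb N$. Every $C^k$ neighborhood of the FLRW Cauchy data contains smooth data for \eqref{EE} whose maximal smooth development has a future inextendible timelike curve of finite length on which $U(\mu)\to+\infty$.
\end{cor}

\noindent\textbf{Remark.} Corollary \ref{C1} is an instability statement for the full equations. We do not prove that shocks form for an open set of data without symmetry. We also do not treat the endpoints $K=0,1$, or classify large Gowdy data.

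\subsection{Difficulties and strategies}

\begin{enumerate}[i)]
\item \emph{The waves never separate.} In \cite{ACY} the data have compact support, and the characteristic strips of distinct speeds soon become disjoint. Here each wave circles the torus many times before the shock. In periodic gas dynamics with variable entropy, repeated interactions can even prevent shocks \cite{TY}. We therefore remove the gradients of the other waves from the equations exactly.

\item \emph{Gravity couples the two sound families at linear order.} This is the term $-\dot R_\mp$ in \eqref{lin}. We cancel its effect by adding a combination of the total energy and momentum densities to the wave amplitude.

\item \emph{The amplitudes can grow.} For $K>1/3$, linear sound waves grow like $t^{(3K-1)/2}$. We obtain uniform bounds for large plane symmetric solutions from a total variation estimate and the momentum constraint.

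\item \emph{No exceptional solution may survive.} Theorem \ref{T1} assumes no sign or size condition. We show that the total variation of a global solution is bounded by a small multiple of its own future supremum, and hence vanishes.
\end{enumerate}

\subsection{New ingredients}

\begin{enumerate}
\item Proposition \ref{key} gives an exact linear system for the inverse foliation density. Its coefficients contain no derivatives of the fluid variables and no second derivatives of $\Phi$.
\item Proposition \ref{unif} bounds the total variation of every smooth plane symmetric solution, uniformly in time.
\item Section \ref{shock} turns these facts into a rigidity theorem for global solutions.
\end{enumerate}

\subsection{A single wave model}

Keeping only the right-moving wave and its self-interaction gives
\[
\p_\tau R+\ell_0^{-1}e^{\gamma\tau}\big(c+\tfrac b2R\big)\p_xR=(\gamma-1)R,\qquad R(0,\cdot)=R_0.
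\]
On the characteristic $x(\tau,z)$ starting at $z$ we have $R=t^{\gamma-1}R_0(z)$. Since $2\gamma-1=3K$,
\[
\p_zx=1+\frac b{2\ell_0}R_0'(z)\,\frac{t^{3K}-1}{3K}.
\]
A nonconstant periodic function has $R_0'<0$ somewhere, so $\p_zx$ reaches zero for every $K>0$. This model explains the form of \eqref{life}. It is not used in the proofs.

\subsection{Main steps in the proof}

\noindent\textbf{Step 1: Reduction.} We eliminate $N$ and $B$ and obtain a diagonal hyperbolic system (Section \ref{red}).

\noindent\textbf{Step 2: Decomposition of waves.} We derive the linear system along sound characteristics (Section \ref{dec}).

\noindent\textbf{Step 3: Data and estimates.} We construct admissible data, show that any breakdown is a shock, and prove the uniform bounds (Sections \ref{data} and \ref{norms}).

\noindent\textbf{Step 4: Shock formation.} We prove Theorem \ref{T1} (Section \ref{shock}).

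\noindent\textbf{Step 5: The time of the shock.} A bootstrap argument near FLRW gives Theorem \ref{T2} (Sections \ref{boot} and \ref{mech}).

\subsection{Other related works}

The areal coordinates \eqref{metric}, the associated balance laws and monotone energies are standard. They are used for weak solutions by Barnes--LeFloch--Schmidt--Stewart \cite{BLSS}, LeFloch--Rendall \cite{LR} and Grubic--LeFloch \cite{GL}. Linear perturbations of FLRW were analyzed by Allen--Rendall \cite{AR}. The relativistic Riemann invariants go back to Taub \cite{Taub}, and Smoller--Temple \cite{ST} proved large data variation bounds for $p=K\mu$ in flat spacetime. Removing the opposite wave from a Riccati equation by an integrating factor is an idea of Lax \cite{Lax}. For shock formation in three dimensions without gravity, see Christodoulou \cite{Chr} and Klainerman--Wang--Yang--Yu \cite{KWYY}.

\section{Reduction of Equations}\label{red}

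We regard $\Phi$ as a map into the hyperbolic plane with metric $dP^2+e^{2P}dQ^2$. We write $\oint$ for the integral over $\mathbb R/\mathbb Z$, and $\|\cdot\|$ for the supremum over the circle and over both signs. Put $v=\tanh u$ and
\begin{gather*}
E=m(\cosh^2u+K\sinh^2u),\qquad \Pi=m(\sinh^2u+K\cosh^2u),\\
J=(1+K)m\sinh u\cosh u,\qquad G=2-\tfrac b2m,\\
\psi_\pm=(\p_\tau\mp X)\Phi,\qquad \ee=\tfrac18(|\psi_+|^2+|\psi_-|^2),\qquad \jj=\tfrac18(|\psi_+|^2-|\psi_-|^2).
\end{gather*}
Note that $E-\Pi=bm$.

\begin{prop}\label{P21}
For solutions of the form \eqref{metric}, the system \eqref{EE} is equivalent to
\begin{gather}
\p_\tau\ell=-G\ell,\qquad \nabla_{\p_\tau\pm X}\,\psi_\pm=(G-1)\psi_\pm-\psi_\mp,\label{geo}\\
\p_\tau E+XJ=GE-\gamma m+(2-G)\ee,\qquad \p_\tau J+X\Pi=GJ+(2-G)\jj,\label{fluid}
\end{gather}
together with the initial condition
\begin{equation}\label{adm}
\oint\ell\,(J+\jj)\,dx=0.
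\end{equation}
The function $N$ is recovered up to a constant factor, and \eqref{adm} holds at all times. Also
\begin{equation}\label{tot}
\begin{split}
\p_\tau(E+\ee)+X(J+\jj)&=G(E+\ee)-\gamma m-\tfrac12\langle\psi_+,\psi_-\rangle,\\
\p_\tau(J+\jj)+X(\Pi+\ee)&=G(J+\jj).
\end{split}
\end{equation}
\end{prop}

\begin{proof}
With derivatives taken in the quotient metric $-N^2dt^2+B^2dx^2$, the $(t,x)$ block of the Einstein tensor is
\[
-\frac2t\nabla_\alpha\nabla_\beta t+g_{\alpha\beta}\Big(\frac{2\Box t}t+\frac{|\nabla t|^2}{t^2}\Big)
-\frac12\langle\p_\alpha\Phi,\p_\beta\Phi\rangle+\frac14g_{\alpha\beta}|\nabla\Phi|^2.
\]
The corresponding three equations are
\begin{equation}\label{NB}
2\p_\tau\log B=E+\ee-1,\qquad 2\p_\tau\log N=\Pi+\ee+1,\qquad 2X\log N=-(J+\jj).
\end{equation}
The first two give $\p_\tau\ell=-G\ell$, so $[\p_\tau,X]=GX$. The third gives \eqref{adm}. The trace-free equation along the orbits is the wave map equation $\nabla^\alpha(t^2\nabla_\alpha\Phi)=0$, that is,
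\begin{equation}\label{wm}
\nabla_\tau(e^{2\tau}\ell\,\p_\tau\Phi)=\nabla_x(e^{2\tau}X\Phi).
\end{equation}
This is the second equation in \eqref{geo}. The Euler equations read
\begin{align*}
\p_\tau E+XJ&=2E\,\p_\tau\log N-(E+\Pi)\,\p_\tau\log B-2Km,\\
\p_\tau J+X\Pi&=2J\,\p_\tau\log(N/B)-(E-\Pi)X\log N.
\end{align*}
Inserting \eqref{NB} gives \eqref{fluid}. From \eqref{geo},
\[
(\p_\tau\pm X)|\psi_\pm|^2=2(G-1)|\psi_\pm|^2-2\langle\psi_+,\psi_-\rangle.
\]
Combining this with \eqref{fluid} yields \eqref{tot}.

Conversely, take a solution of \eqref{geo}--\eqref{adm}. Define $N$ initially by the third equation in \eqref{NB}, and at later times by the second. Put $B=Nt\ell$ and $\mu=m/(Nt)^2$. The first equation in \eqref{NB} then holds. The third is propagated, because \eqref{tot} gives $\p_\tau(\ell(J+\jj))+\p_x(\Pi+\ee)=0$. The mixed Einstein equations hold identically. The remaining one, the trace along the orbits, follows from the Bianchi identity and the Euler equations, since $dt\ne0$.
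\end{proof}

The sound speeds and the associated derivatives are
\[
\Lambda_\pm=\tanh(u\pm\omega)=\frac{v\pm c}{1\pm cv},\qquad D_\pm=\p_\tau+\Lambda_\pm X,\qquad \Gamma_\pm=\cosh(u\pm\omega).
\]
The reflection $(x,u)\mapsto(-x,-u)$ preserves the system and exchanges the two families. So it is enough to check each identity for the sign $+$.

\begin{lem}\label{diag}
The equations \eqref{fluid} are equivalent to $D_\pm R_\pm=F_\pm$, where
\begin{equation}\label{F}
F_\pm=\frac G{2\kappa}+\Big(w_0-\frac\ee2\Big)\Big(\pm\Lambda_\pm-\frac1\kappa\Big)\pm\frac\jj2\Big(1\mp\frac{\Lambda_\pm}\kappa\Big).
\end{equation}
\end{lem}

\begin{proof}
Let $\chi=(1+K)m\,\frac{1+cv}{1-cv}$. The definitions give
\[
J-\Lambda_-E=\frac\chi{2\kappa},\qquad \Pi-\Lambda_-J=\frac{\Lambda_+\chi}{2\kappa}.
\]
The operator $\p_s$ multiplies $E,J,\Pi$ by $2\kappa$. Also $\p_uE=\p_u\Pi=(1+K)m\sinh2u$ and $\p_uJ=(1+K)m\cosh2u$. Hence
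\[
dJ-\Lambda_-dE=\chi\,dR_+,\qquad d\Pi-\Lambda_-dJ=\Lambda_+\chi\,dR_+.
\]
The second equation in \eqref{fluid} minus $\Lambda_-$ times the first is therefore
\[
\chi D_+R_+=\frac{G\chi}{2\kappa}+\gamma m\Lambda_-+\frac{bm}2(\jj-\Lambda_-\ee).
\]
Now use $bm/\chi=1-\Lambda_+/\kappa$ and $bm\Lambda_-/\chi=\Lambda_+-1/\kappa$.
\end{proof}

Near FLRW, \eqref{F} gives $F_\pm=(\gamma-1)R_\pm-R_\mp+O(|R|^2+|\psi|^2)$, which leads to \eqref{lin}.

The unknowns $(R_\pm,\ell,\Phi,\psi_\pm)$ thus solve a diagonal, hence symmetric, hyperbolic system. We use the standard local theory \cite[Chapter 2]{Maj}. Smooth data have a unique smooth solution, which depends smoothly on parameters. It can be continued as long as its values stay in a compact subset of the state space and its first $x$-derivatives stay bounded.

\section{Decomposition of Waves}\label{dec}

Define the characteristics by $\p_\tau x_\pm(\tau,z)=\Lambda_\pm/\ell$ and $x_\pm(0,z)=z$. The inverse foliation densities and the waves are
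\[
\rho_\pm=\ell\,\p_zx_\pm>0,\qquad w_\pm=\pm XR_\pm.
\]
In the coordinates $(\tau,z)$ of either family, $D_\pm$ becomes $\p_\tau$. Moreover $\p_z=\rho_\pm X$ and $\rho_\pm dz=\ell\,dx$. Differentiating the flow gives
\begin{equation}\label{rho}
D_\pm\rho_\pm=(X\Lambda_\pm-G)\rho_\pm.
\end{equation}
In place of the pair $(\rho,\rho w)$ of \cite{ACY}, we use
\begin{equation}\label{pair}
\tilde\rho_\pm=e^\tau m^{1/2}\Gamma_\pm\rho_\pm,\qquad V_\pm=\rho_\pm\big(w_\pm+\tfrac12f_\pm-w_0\big),
\end{equation}
where
\begin{equation}\label{f}
f_\pm=E+\ee\pm\frac{J+\jj}\kappa=bm\Gamma_\pm^2+\ee\pm\frac\jj\kappa>0.
\end{equation}

\begin{prop}\label{key}
Along each sound characteristic,
\begin{equation}\label{sys}
D_\pm\tilde\rho_\pm=e^\tau A_\pm V_\pm,\qquad
D_\pm V_\pm=\big(2w_0-\gamma m-\tfrac14\langle\psi_+,\psi_-\rangle\big)\rho_\pm=e^{-\tau}H_\pm\tilde\rho_\pm,
\end{equation}
where
\[
A_\pm=\frac{m^{1/2}}{2\Gamma_\pm},\qquad H_\pm=\frac{2w_0-\gamma m-\frac14\langle\psi_+,\psi_-\rangle}{m^{1/2}\Gamma_\pm}.
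\]
\end{prop}

\begin{proof}
We take the sign $+$ and omit it where no confusion can arise.

\emph{The equation for $V$.} Put $h=J+\jj+(\Pi+\ee)/\kappa$ and $S=-\gamma m-\frac12\langle\psi_+,\psi_-\rangle$. By \eqref{tot}, $\p_\tau f+Xh=Gf+S$. With \eqref{rho} this gives
\begin{equation}\label{a1}
D(\rho f)=\rho\big(X(\Lambda f-h)+S\big).
\end{equation}
Since $E+J/\kappa=m\cosh^2u\,(1+cv)^2$, a direct calculation gives
\[
\Lambda f-h=\frac{bm}{2\kappa}+\ee\Big(\Lambda-\frac1\kappa\Big)-\jj\Big(1-\frac\Lambda\kappa\Big).
\]
Comparison with \eqref{F} shows that $F_+=(1-w_0)/\kappa+w_0\Lambda-\frac12(\Lambda f-h)$. As $\rho w=\p_zR_+$, we obtain
\begin{equation}\label{a2}
D(\rho w)=\rho XF_+=\rho\big(w_0X\Lambda-\tfrac12X(\Lambda f-h)\big).
\end{equation}
Add \eqref{a2}, one half of \eqref{a1}, and $-w_0$ times \eqref{rho}. All $X$-derivatives cancel, and we are left with
\[
DV=\rho\big(w_0G+\tfrac12S\big)=\rho\big(2w_0-\gamma m-\tfrac14\langle\psi_+,\psi_-\rangle\big).
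\]

\emph{The equation for $\tilde\rho$.} Let $\delta=\Lambda_+-\Lambda_-$. The addition formulas give
\begin{equation}\label{add}
(\kappa-\Lambda)\delta=\Gamma^{-2}=1-\Lambda^2.
\end{equation}
We have $D\log m^{1/2}=\kappa(F_+-Du)$, $D\log\Gamma=\Lambda Du$ and $X\Lambda=\Gamma^{-2}Xu$. Hence
\[
D\log\tilde\rho=1-G+\kappa F_+-(\kappa-\Lambda)Du+\Gamma^{-2}Xu.
\]
Subtract the equations for $R_+$ and $R_-$, and use $XR_-=w-2Xu$. This gives
\[
Du=\tfrac12(F_+-F_-)-\tfrac12\delta w+\delta Xu.
\]
By \eqref{add} the terms containing $Xu$ cancel, so
\begin{equation}\label{a3}
D\log\tilde\rho=1-G+\frac w{2\Gamma^2}+\kappa F_+-\frac{\kappa-\Lambda}2(F_+-F_-).
\end{equation}
From \eqref{F}, $F_+-F_-=(w_0-\frac\ee2)(2\Lambda-\delta)+\frac\jj2(2-\delta/\kappa)$. Using \eqref{add} again,
\begin{align*}
\frac{\kappa-\Lambda}2(F_+-F_-)&=\Big(w_0-\frac\ee2\Big)\Big(\kappa\Lambda-1+\frac1{2\Gamma^2}\Big)+\frac\jj2\Big(\kappa-\Lambda-\frac1{2\kappa\Gamma^2}\Big),\\
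\kappa F_+&=\frac G2+\Big(w_0-\frac\ee2\Big)(\kappa\Lambda-1)+\frac\jj2(\kappa-\Lambda).
\end{align*}
Insert these in \eqref{a3}, and use $1-G/2=bm/4$ and \eqref{f}. The result is
\[
D\log\tilde\rho=\frac{w-w_0+\frac12f}{2\Gamma^2}=\frac V{2\Gamma^2\rho},
\]
which is the first equation in \eqref{sys}.
\end{proof}

The quotient $y_\pm=e^\tau V_\pm/\tilde\rho_\pm$ therefore satisfies a Riccati equation:
\begin{equation}\label{ric}
D_\pm y_\pm=y_\pm-A_\pm y_\pm^2+H_\pm,\qquad D_\pm\log\tilde\rho_\pm=A_\pm y_\pm.
\end{equation}
It determines the wave through
\begin{equation}\label{wy}
w_\pm=m^{1/2}\Gamma_\pm\big(y_\pm-Y_\pm(m,u)\big)-\tfrac12\Big(\ee\pm\frac\jj\kappa\Big),\qquad
Y_\pm(m,u)=\frac{\frac12bm\Gamma_\pm^2-w_0}{m^{1/2}\Gamma_\pm}.
\end{equation}
At the FLRW state, $\Gamma_\pm=b^{-1/2}$. The values $A_0$ of $A_\pm$ and $Y_0$ of $Y_\pm$ there satisfy
\begin{equation}\label{bg}
A_0=\tfrac12\sqrt{3b},\qquad A_0Y_0=1-\gamma,\qquad 1-2A_0Y_0=3K.
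\end{equation}

\section{Construction of Initial Data}\label{data}

Take any smooth $(\ell,m,u,\Phi,\p_\tau\Phi)$ with $\ell,m>0$. The map
\[
a\mapsto\oint\ell m\sinh(2u+2a)\,dx
\]
is a diffeomorphism of $\mathbb R$. So there is a unique constant $a$ for which replacing $u$ by $u+a$ gives admissible data, and $a$ depends smoothly on parameters.

Apply this to $\ell=\ell_0$ and $(s,u,\Phi,\p_\tau\Phi)=\eps(s^0,u^0,\Phi^0,\Phi^1)$, where the profiles are smooth and $\oint u^0dx=0$. Then $a=O(\eps^2)$, and we obtain a family as in Theorem \ref{T2} with $\dot R_\pm(0)=s^0\pm u^0$. By \eqref{NB}, with $N(1,0)$ fixed, the induced metric, the second fundamental form and the fluid data converge to those of FLRW in every $C^k$ as $\eps\to0$.

\section{Estimates of Norms}\label{norms}

\begin{prop}\label{break}
For any admissible Gowdy data, $\|\psi(\tau)\|\le e^{2\tau}\|\psi(0)\|$. If $\tau_*<\infty$, then a shock forms and $\min_{\pm,z}\tilde\rho_\pm(\tau,z)\to0$ as $\tau\to\tau_*$.
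\end{prop}

\begin{proof}
Since $G\le2$, the bound on $\psi$ follows from \eqref{geo} and Gr\"onwall's inequality.

Suppose $\tau_*<\infty$. By \eqref{F}, $F_\pm$ is bounded above. So $R_\pm$ is bounded above, and $m=3e^{\kappa(R_++R_-)}$ is bounded. It follows that $F_\pm$, and hence $R_\pm$, is bounded on both sides. Now \eqref{geo} and \eqref{NB} give (a). In particular $A_\pm$, $A_\pm^{-1}$ and $H_\pm$ are bounded.

The linear system \eqref{sys} has bounded coefficients. Hence $(\tilde\rho_\pm,V_\pm)$ converges uniformly, as $\tau\to\tau_*$, to a continuous function of $z$. The two components of the limit never vanish together, by Gr\"onwall's inequality applied backward.

Suppose both limits $\tilde\rho_\pm(\tau_*,\cdot)$ were everywhere positive. Then $y_\pm$, $w_\pm$ and $\p_xR_\pm$ would be bounded. Differentiating \eqref{geo} in $x$ would bound $\p_x\ell$, and then $\p_x\psi_\pm$, which solves a linear system with bounded coefficients. The solution would extend past $\tau_*$, which is impossible.

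So one of the limits vanishes at some $z_*$. There $V\neq0$, and $V<0$ because $\tilde\rho$ is positive at earlier times. By \eqref{sys}, both $\tilde\rho$ and $\rho$ are comparable to $\tau_*-\tau$ on this characteristic, and $w\lesssim-(\tau_*-\tau)^{-1}$ near $\tau_*$.

By \eqref{ric}, both $y_\pm$, and hence both $w_\pm$, are bounded above everywhere. Also
\[
(\p_\tau+vX)R_\pm=F_\pm-|\Lambda_\pm-v|\,w_\pm,
\]
where $|\Lambda_\pm-v|$ has a positive lower bound. Finally, $U=(Nt)^{-1}\cosh u\,(\p_\tau+vX)$ and
\[
\log\mu=\log3+\kappa(R_++R_-)-2\log(Nt).
\]
The derivatives of $\log N$ are bounded by \eqref{NB}. This proves (b).
\end{proof}

We now introduce
\begin{gather*}
L=\oint\ell\,dx,\qquad M=\oint\ell m\,dx,\qquad \mathcal E=\oint\ell E\,dx,\qquad \bar m=\frac{\mathcal E}L,\\
\OO=\sum_\pm\oint|\p_xR_\pm|\,dx=\sum_\pm\oint\rho_\pm|w_\pm|\,dz.
\end{gather*}
By \eqref{geo} and \eqref{fluid},
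\begin{equation}\label{LE}
L'=-2L+\tfrac b2M,\qquad \mathcal E'=-\gamma M+\tfrac b2\oint\ell m\,\ee\,dx.
\end{equation}
At each time, \eqref{adm} provides a point where $|J|\le\|\jj\|$. So, as long as $R$ and $\psi$ stay in a fixed bounded set,
\begin{equation}\label{mean}
\|u\|+\|m-\bar m\|\lesssim\OO+\|\psi\|^2,\qquad
\bar m'=\tfrac b2\bar m(3-\bar m)+O(\OO+\|\psi\|^2).
\end{equation}
The second statement follows from the first and \eqref{LE}, since $2-\gamma=3b/2$.

\begin{prop}\label{unif}
For any admissible plane symmetric data, $\OO$, $|u|$, $m$ and $m^{-1}$ are bounded on $[0,\tau_*)$, even if $\tau_*=\infty$. Moreover $L\le Ce^{-\nu\tau}$ for some constants $C,\nu>0$.
\end{prop}

\begin{proof}
Here $\psi=0$. By \eqref{LE}, $\mathcal E'=-\gamma M$ and $(L+\frac b{2\gamma}\mathcal E)'=-2L$. Thus $L$ and $\mathcal E$ are bounded, and $\int_0^{\tau_*}(L+M)\,d\tau<\infty$. Integrating the second equation in \eqref{sys},
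\[
\oint|V_\pm(\tau)|\,dz\le\oint|V_\pm(0)|\,dz+\int_0^\tau(2w_0L+\gamma M)\,d\tau'\le C.
\]
We have $f_\pm>0$, and $\oint\ell f_\pm dx=\mathcal E$ by \eqref{adm}. So \eqref{pair} gives
\[
\oint\rho_\pm|w_\pm|\,dz\le\oint|V_\pm|\,dz+\tfrac12\mathcal E+w_0L\le C.
\]
This bounds $\OO$. By \eqref{adm}, $u$ has a zero at each time, so $u$ is bounded. The oscillation of $\log m$ is bounded as well. Hence $m$ is comparable to $\bar m$, and $\vartheta=M/\mathcal E$ lies in an interval $[\vartheta_0,1]$ with $\vartheta_0>0$.

From \eqref{LE},
\[
\bar m'=\bar m\big(2-\vartheta(\gamma+\tfrac b2\bar m)\big).
\]
The right side is positive for $\bar m<3$ and negative for $\bar m>4/(b\vartheta_0)$. Therefore $\bar m$ and $m$ are bounded above and below. Finally $\mathcal E'\le-\gamma\vartheta_0\mathcal E$, so $L=\mathcal E/\bar m$ decays exponentially.
\end{proof}

\section{Shock formation}\label{shock}

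We prove Theorem \ref{T1}. If $u\equiv0$ and $m$ is constant initially, the system reduces to
\begin{equation}\label{logistic}
m'=\tfrac b2m(3-m),\qquad u=0,
\end{equation}
which has global solutions. By \eqref{NB}, $N$ is independent of $x$, and so is $B$ after a change of the coordinate $x$. These solutions are homogeneous.

By Proposition \ref{break}, it remains to show that a plane symmetric solution with $\tau_*=\infty$ has $\OO\equiv0$. Fix such a solution. By Proposition \ref{unif}, the functions $A_\pm$, $A_\pm^{-1}$ and $H_\pm$ are bounded for all time. We drop the index $\pm$. Since $\oint\ell w\,dx=0$, we will twice use the implication
\begin{equation}\label{oneside}
w_\pm(\tau,\cdot)\ge-\beta\ \text{ for both signs}\quad\Longrightarrow\quad\OO(\tau)\le4\beta L(\tau).
\end{equation}

\medskip\noindent\textbf{Convergence to FLRW.}
There is a constant $C$ such that $y\le-C$ implies $Dy\le-\frac12Ay^2$ in \eqref{ric}. Such a value of $y$ would lead to blow-up in finite time. Hence $y\ge-C$ everywhere, and $w$ is bounded below by \eqref{wy}. Then \eqref{oneside} gives $\OO\lesssim e^{-\nu\tau}$. By \eqref{mean} and the lower bound on $\bar m$, we conclude that $\bar m\to3$, and that $(m,u)\to(3,0)$ uniformly.

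\medskip\noindent\textbf{Vanishing of the total variation.}
Write $\mathcal R(m,u,y)$ for the right side of the Riccati equation \eqref{ric}. Every solution of \eqref{logistic} has $w=0$, that is, $y=Y(m,0)$. So for all $m>0$,
\begin{equation}\label{hom}
\tfrac b2m(3-m)\,\p_mY(m,0)=\mathcal R\big(m,0,Y(m,0)\big).
\end{equation}
Put $\bar y(\tau)=Y(\bar m(\tau),0)$ and $\zeta=y-\bar y$. Then
\[
D\zeta=-A\zeta^2+(1-2A\bar y)\zeta+r,\qquad r=\mathcal R(m,u,\bar y)-\p_mY(\bar m,0)\,\bar m'.
\]
By \eqref{mean} and \eqref{hom}, $|r|\le C_1\OO$. By \eqref{bg} and the convergence just proved, there is $\tau_1$ such that $1-2A\bar y\ge2K$ for $\tau\ge\tau_1$.

Let $\OO^*(\tau)=\sup_{\tau'\ge\tau}\OO(\tau')$. Suppose that $\zeta<-C_1\OO^*(\tau)/K$ at some point at a time $\tau\ge\tau_1$. As long as $\zeta$ stays below this number along the characteristic,
\[
D\zeta\le-A\zeta^2+2K\zeta-K\zeta\le-A\zeta^2.
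\]
So it does stay below, and it tends to $-\infty$ in finite time. This is impossible. Hence $\zeta\ge-C_1\OO^*/K$ for $\tau\ge\tau_1$.

Now \eqref{wy} and \eqref{mean} give
\[
w=m^{1/2}\Gamma\big(\zeta+Y(\bar m,0)-Y(m,u)\big)\ge-C\OO^*.
\]
By \eqref{oneside}, $\OO(\tau)\le Ce^{-\nu\tau}\OO^*(\tau)$ for $\tau\ge\tau_1$. Taking the supremum over later times,
\[
\OO^*(\tau)\le Ce^{-\nu\tau}\OO^*(\tau).
\]
Since $\OO^*$ is finite, $\OO(\tau_2)=0$ for some large $\tau_2$.

\medskip\noindent\textbf{Return to the initial time.}
We have $D_\pm(\p_zR_\pm)=\p_zF_\pm$, where $F_\pm$ is a smooth function of the bounded pair $(R_+,R_-)$. Integration in $z$ and $\tau$ gives
\[
\OO(\tau)\le\OO(\tau_2)+C\int_\tau^{\tau_2}\OO\,d\tau'\qquad(0\le\tau\le\tau_2).
\]
Therefore $\OO(0)=0$. So $m$ and $u$ are initially constant, and $u=0$ by \eqref{adm}. This proves Theorem \ref{T1}.\hfill$\Box$

\section{Bootstrap argument}\label{boot}

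We turn to the family in Theorem \ref{T2}. Fix $\Theta>0$, and define $T_\eps$ by $\eps e^{3KT_\eps}=\Theta$. Constants may depend on the family and on $\Theta$, but not on $\eps$. Along each characteristic define
\[
\hat\rho=\frac{\tilde\rho}{\tilde\rho|_{\tau=0}}\exp\Big(-Y_0\int_0^\tau A\,d\tau'\Big),\qquad
\hat V=e^{-3K\tau}\hat\rho\,(y-Y_0).
\]
By \eqref{ric},
\begin{equation}\label{hat}
D\hat\rho=Ae^{3K\tau}\hat V,\qquad
D\hat V=(1-2AY_0-3K)\hat V+e^{-3K\tau}(Y_0-AY_0^2+H)\hat\rho.
\end{equation}
Initially $\hat\rho=1$ and $\hat V=O(\eps)$. Both expressions in parentheses vanish at FLRW, by \eqref{bg} and \eqref{hom}. So they are $O(|R|+|\psi|^2)$.

\begin{prop}\label{small}
For small $\eps>0$ and $0\le\tau_1\le\tau<\min(\tau_*,T_\eps)$,
\begin{gather}
\|R(\tau)\|+\|\psi(\tau)\|\lesssim\eps e^{(\gamma-1)\tau},\qquad \|\hat V(\tau)\|\lesssim\eps,\label{s1}\\
|\hat V(\tau,z)-\hat V(\tau_1,z)|\lesssim\eps\big(\eps^{1/3}+e^{-\gamma\tau_1}\big).\label{s2}
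\end{gather}
\end{prop}

\begin{proof}
On an initial subinterval, make the bootstrap assumption
\begin{equation}\label{BA}
\|R\|+\|\psi\|\le\eps^{3/4}e^{(\gamma-1)\tau}.
\end{equation}
Since $(\gamma-1)/(3K)<1/3$, we have $e^{(\gamma-1)\tau}\lesssim\eps^{-1/3}$. Also $T_\eps\lesssim|\log\eps|$. Thus, with $\alpha=\eps^{1/3}$ and $\eps$ small,
\begin{equation}\label{alpha}
\|R\|+\|\psi\|+\int_0^\tau(\|R\|+\|\psi\|)\,d\tau'\le\alpha,\qquad \|\psi\|^2\lesssim\eps^{7/6}e^{(\gamma-1)\tau}.
\end{equation}
It follows that $\ell=\ell_0e^{-\gamma\tau}(1+O(\alpha))$ and $\Phi=O(\alpha)$. Gr\"onwall's inequality for $R$ and $\psi$ also gives the crude bound
\begin{equation}\label{crude}
\|R\|+\|\psi\|\lesssim\eps e^{C\tau}.
\end{equation}

\medskip\noindent\emph{Gravitational waves.}
We use the coordinates $(P,Q)$, in which the Christoffel terms are $O(|\psi|^2)$. Put
\[
\bar\Phi=\oint\Phi\,dx,\qquad I=\ell_0^{-1}e^{\gamma\tau}\oint\ell\,\p_\tau\Phi\,dx,\qquad Z_\pm=\psi_\pm+\Phi-\bar\Phi.
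\]
Then $\bar\Phi'=I+O(\alpha\|\psi\|)$ and $|Z_\pm-\psi_\pm|\lesssim e^{-\gamma\tau}\|\psi\|$. Integrating \eqref{wm} over the circle gives
\[
I'=(\gamma-2)I+O(\alpha\|\psi\|).
\]
Since $(\p_\tau\pm X)\Phi=\psi_\mp$, the term $-\psi_\mp$ in \eqref{geo} cancels in the equation for $Z_\pm$:
\[
(\p_\tau\pm X)Z_\pm=(\gamma-1)Z_\pm-I+O\big((\alpha+e^{-\gamma\tau})\|\psi\|\big).
\]
Let $n(\tau)=e^{(1-\gamma)\tau}\|\psi(\tau)\|$. The equation for $I$ yields $\int_0^\tau e^{(1-\gamma)\tau'}|I|\,d\tau'\lesssim\eps+\alpha\int_0^\tau n\,d\tau'$. The equation for $Z_\pm$ then gives
\[
n(\tau)\lesssim\eps+\int_0^\tau(\alpha+e^{-\gamma\tau'})\,n\,d\tau'+e^{-\gamma\tau}n(\tau).
\]
The last term can be absorbed after a fixed time, and before that time we use \eqref{crude}. As $\alpha T_\eps\to0$, Gr\"onwall's inequality gives $n\lesssim\eps$.

\medskip\noindent\emph{Sound waves.}
Set
\[
\NN(\tau)=e^{(1-\gamma)\tau}\big(\|R\|+\|\psi\|^2\big),\qquad \mathcal V(\tau)=\sup_{\tau'\le\tau}\|\hat V(\tau')\|.
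\]
The first equation in \eqref{hat} gives $\hat\rho\lesssim1+e^{3K\tau}\mathcal V$. Since $3K=2\gamma-1$, the second gives
\begin{equation}\label{DV}
|D\hat V|\lesssim\big(\|R\|+\|\psi\|^2\big)\mathcal V+e^{-\gamma\tau}\NN.
\end{equation}
By \eqref{alpha}, therefore,
\begin{equation}\label{Vb}
\mathcal V(\tau)\lesssim\eps+\int_0^\tau e^{-\gamma\tau'}\NN\,d\tau'.
\end{equation}
By \eqref{pair}, \eqref{bg} and \eqref{alpha}, $\rho$ is comparable to $e^{-\gamma\tau}\hat\rho$. By \eqref{wy}, $|w|\lesssim|y-Y_0|+|R|+|\psi|^2$. Integrating $\rho|w|$ in $z$, and using $L\lesssim e^{-\gamma\tau}$, we find
\begin{equation}\label{Ob}
e^{(1-\gamma)\tau}\OO\lesssim\mathcal V+e^{-\gamma\tau}\NN.
\end{equation}
Next, \eqref{mean} gives
\begin{gather*}
\|R\|\lesssim|\bar m-3|+\OO+\|\psi\|^2,\\
(\bar m-3)'=(\gamma-2+O(\alpha))(\bar m-3)+O(\OO+\|\psi\|^2).
\end{gather*}
The homogeneous part of this equation makes $e^{(1-\gamma)\tau}(\bar m-3)$ decay at the rate $1+O(\alpha)$. Combining this with \eqref{alpha}, \eqref{Vb} and \eqref{Ob},
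\[
\NN(\tau)\lesssim\eps+\int_0^\tau e^{-\gamma\tau'}\NN\,d\tau'+\sup_{\tau'\le\tau}e^{-\gamma\tau'}\NN(\tau').
\]
Choose a large $\tau_0$, independent of $\eps$. The contribution of $\tau'\le\tau_0$ is $O(\eps)$ by \eqref{crude}. The rest is at most $Ce^{-\gamma\tau_0}\sup_{\tau'\le\tau}\NN$ and can be absorbed. Hence $\NN\lesssim\eps$, and $\mathcal V\lesssim\eps$ by \eqref{Vb}.

We have proved \eqref{s1}, which improves \eqref{BA}. By continuity, the estimates hold on the whole interval. Integrating \eqref{DV} from $\tau_1$ to $\tau$ gives \eqref{s2}.
\end{proof}

\section{Instability mechanism}\label{mech}

\begin{proof}[Proof of Theorem \ref{T2}]
\emph{The linear profile.}
The FLRW solution is global, so $\tau_*\to\infty$ as $\eps\to0$. On each bounded time interval the solution depends smoothly on $\eps$. Thus $R/\eps\to\dot R$, and $\hat V/\eps$ converges uniformly to a limit $\dot V$. By \eqref{wy},
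\[
\dot V_\pm=\pm\sqrt{b/3}\;\ell_0^{-1}e^{(1-\gamma)\tau}\p_x\dot R_\pm+O\big(e^{-3K\tau}|\dot R|\big),
\]
evaluated on the FLRW characteristics. Divide \eqref{s1} and \eqref{s2} by $\eps$ and let $\eps\to0$. We obtain, for all $\tau\ge\tau_1\ge0$,
\begin{equation}\label{linb}
\|\dot R(\tau)\|\lesssim e^{(\gamma-1)\tau},\qquad \|\dot V(\tau)-\dot V(\tau_1)\|\lesssim e^{-\gamma\tau_1}.
\end{equation}
So the limits $\Psi_\pm$ exist uniformly, and $\dot V_\pm\to\sqrt{b/3}\,\Psi_\pm$.

\medskip\noindent\emph{Positivity of $\Psi_*$.}
The functions $\Psi_\pm$ have mean zero, since they are uniform limits of derivatives. If $\Psi_*=0$, they therefore vanish. Then, for each $k\ne0$, the $k$th Fourier coefficient of $e^{(1-\gamma)\tau}\dot R$ tends to $0$ in $\mathbb C^2$.

By \eqref{lin}, this coefficient solves a linear $2\times2$ system with zero trace. Every solution of that system is bounded. Indeed, we may apply \eqref{linb} to the families of Section \ref{data} with profiles of frequency $\pm k$. The fundamental matrix is thus bounded and has determinant $1$, so its inverse is bounded. Hence the coefficient vanishes initially. This holds for every $k\ne0$, contrary to the assumption on $\dot R$. So $\Psi_*>0$.

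\medskip\noindent\emph{Vanishing of the inverse foliation density.}
Let $\Theta_*=6K/(b\Psi_*)$ and take $\Theta=2\Theta_*$. Fix $\tau_1$. By \eqref{s2} and \eqref{linb}, for $\tau_1\le\tau<\min(\tau_*,T_\eps)$,
\[
\hat V_\pm=\eps\big(\sqrt{b/3}\,\Psi_\pm+O(e^{-\gamma\tau_1})+o(1)\big)\qquad\text{as }\eps\to0.
\]
Also $A=A_0+O(\eps^{1/3})$ and $A_0\sqrt{b/3}=b/2$. Integrate the first equation in \eqref{hat}. The interval $[0,\tau_1]$ contributes $O(\eps e^{3K\tau_1})$. Letting first $\eps\to0$ and then $\tau_1\to\infty$, we get
\begin{equation}\label{final}
\hat\rho_\pm(\tau,z)=1+\frac b{6K}\,\eps e^{3K\tau}\Psi_\pm(z)+o(1),
\end{equation}
uniformly in $z$ and in $\tau<\min(\tau_*,T_\eps)$.

The function $\hat\rho_\pm$ is positive before $\tau_*$. So \eqref{final} forces $\tau_*<T_\eps$ for small $\eps$, and $\limsup\eps t_*^{3K}\le\Theta_*$. By Proposition \ref{break}, a shock forms and $\min\hat\rho_\pm\to0$ as $\tau\to\tau_*$. Then \eqref{final} gives $\liminf\eps t_*^{3K}\ge\Theta_*$. This proves \eqref{life}. The last assertion of the theorem follows from \eqref{alpha}.
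\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Take a family from Section \ref{data} with nonconstant $s^0$, and let $\eps>0$ be small. By Theorem \ref{T2}, a shock forms. The solution on $[1,t_*)\times\mathbb T^3$ is a globally hyperbolic development of the data, so it embeds in the maximal one. The sound characteristic in (b) is timelike, and it has finite length by (a). The scalar $U(\mu)$ tends to $+\infty$ along it. Hence this curve has no future endpoint in any smooth development.
\end{proof}

\end{document}
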